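\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}

\title[Herzog's conjecture on cotangent homology]{Herzog's conjecture on cotangent homology and derived higher conormal modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
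Let $R$ be a noetherian local ring, let $I\subsetneq R$ be an ideal of finite
projective dimension, and let $S=R/I$. In 1980 Herzog conjectured that $I$ is a
complete intersection as soon as the cotangent complex $L_{S/R}$ has bounded
homology. We prove this conjecture in all characteristics, including mixed
characteristic. More generally, if $I$ is not a complete intersection and $M$ is
any nonzero finitely generated $S$-module, then the Andr\'e--Quillen homology and
cohomology of $S$ over $R$ with coefficients in $M$ are nonzero in infinitely many
degrees. The same holds for each derived higher conormal module. Thus,
boundedness of a single positive layer of the derived $I$-adic filtration forces
every layer to be a free module.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $R$ be a noetherian local ring, let $I\subsetneq R$ be an ideal of finite
projective dimension, and set $S=R/I$. The conormal module $I/I^2$ is the first
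homology module of the cotangent complex $L=L_{S/R}$ \cite{Andre,Quillen}. For an
$S$-module $M$, write
$$
D_n(S/R;M)=\Tor_n^S(L,M)\quad\text{and}\quad D^n(S/R;M)=\Ext_S^n(L,M)
$$
for Andr\'e--Quillen homology and cohomology; these are also denoted by $T_n$ and
$T^n$. If $I$ is a complete intersection, that is, if it is generated by a
regular sequence, then $I/I^2$ is free and both modules vanish for $n\ge2$.

The cotangent complex also governs the higher layers of the $I$-adic filtration.
For $q\ge1$, we call the derived symmetric power
$$
\cC^q=\Sym_S^q(L[-1])
$$
the $q$th \emph{derived conormal module} of $I$. It is the $q$th layer of the
derived $I$-adic filtration, and it equals $I^q/I^{q+1}$ when $I$ is a complete
intersection. H\`a and Minh \cite{HaMinh} recently showed that a squarefree
monomial ideal is a complete intersection once a single quotient $I^r/I^q$, with
$1\le r<q$ and $q\ge3$, is Cohen--Macaulay. We ask whether a single layer of the
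derived filtration detects complete intersections among all ideals of finite
projective dimension. For the first layer, this is a classical problem.

Three conjectures have guided the work on that layer. Ferrand \cite{Ferrand} and
Vasconcelos \cite{Vasconcelos} proved that $I$ is a complete intersection if
$I/I^2$ is free. Vasconcelos conjectured that finite projective dimension is
enough, and Briggs \cite{Briggs} proved this. Quillen conjectured that $I$ is a
complete intersection if $L$ has finite projective dimension. This was proved by
Avramov and Halperin \cite{AH} in characteristic zero and by Avramov
\cite{Avramov} in general. Briggs and Iyengar \cite{BI} obtained a common
generalization of the two results.

The third conjecture appears in Herzog's 1980 lectures \cite{Herzog}, where the
cotangent functors are studied for rings containing $\mathbb Q$. It predicts that
$$
D_n(S/R;S)=0\text{ for }n\gg0
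\ \Longrightarrow\
I\text{ is a complete intersection}.
$$
Herzog proved it for rings of characteristic zero over which every finitely
generated module has a rational Poincar\'e series. For ideals in the linkage
class of a complete intersection, see Ulrich \cite{Ulrich}. The general case has
remained open; see the appendix to \cite{Herzog} and
\cite[Conjecture~5.1]{Ficarra}.

We prove Herzog's conjecture, with no restriction on the characteristic and with
arbitrary finitely generated coefficients. Theorem~\ref{thm:main} shows that, for
every nonzero finitely generated $S$-module $M$,
\begin{align*}
D_n(S/R;M)=0\text{ for }n\gg0
&\Longleftrightarrow D^n(S/R;M)=0\text{ for }n\gg0\\
&\Longleftrightarrow I\text{ is a complete intersection}.
\end{align*}
It also shows that, for every fixed $q\ge1$,
$$
\cC^q\text{ has bounded homology}
\Longleftrightarrow
I\text{ is a complete intersection}.
$$
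Corollary~\ref{cor:global} gives the corresponding statements for homomorphisms of
noetherian rings and for the derived modules of K\"ahler $q$-forms.

When $M$ is the residue field $k$, the first statement is Avramov's theorem. The
case $M=S$ does not follow from it formally. Avramov's theorem says that the
minimal free model of $L$ is infinite unless $I$ is a complete intersection. One
still has to rule out that this infinite complex is eventually exact, as every
infinite free resolution is.

The proof depends on the characteristic of $k$. In characteristic zero, we follow
Herzog in comparing the growth of $L$ with that of a free resolution, but we do
not need rationality. If $b_n$ are the ranks in the minimal model of $L$ and
$\rho$ is the radius of convergence of $\sum b_nt^n$, then
$$
\sum_{n\le N}b_n\rho^n=O(\log N).
$$
This is an adaptation of estimates of F\'elix, Halperin, and Thomas for rational
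homotopy groups \cite{FHT82,FHT13}. We then show that such sums cannot be $o(N)$
for an eventually exact minimal complex. The argument is an asymptotic version of
Gerko's bound \cite{Gerko} on the number of Tor-independent modules over an
artinian ring.

In residue characteristic $p>0$, the ranks of $L$ are no longer the deviations of
$R\to S$, and we use Frobenius instead. There is a natural operation $\vartheta$ of
degree $2p-1$ from a cotangent complex to its Frobenius pullback. After passing to
a Koszul complex, a high Frobenius pullback is free. It is therefore enough to
show that every power of $\vartheta$ is nonzero on $D_*(S/R;k)$ in infinitely many
degrees. We prove this by showing that the obstructions lie in a space of
negligible size. Operations of this type are studied by Goerss \cite{Goerss}, and
the related higher divided powers were applied to Quillen's conjectures by Turner
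\cite{Turner} and Sch\"urg \cite{Schurg}. Our size estimate adapts the depth and
orbit arguments for homotopy Lie algebras in \cite{FHJLT,FHT09}.

Section~\ref{sec:preliminaries} fixes notation and recalls what we need about
minimal models. Section~\ref{sec:zero} treats characteristic zero, and
Section~\ref{sec:positive} treats positive residue characteristic; these two
sections are independent. Section~\ref{sec:main} deduces the main theorem and its
consequences.

\section{Preliminaries}\label{sec:preliminaries}

We keep the notation $R$, $I$, $S$, $L$ of the introduction. Let $\m$ be the
maximal ideal of $S$, let $k=S/\m$, and let $K$ be the Koszul complex on a
generating set of $\m$. We write $\ell$ for length.

Complexes are graded homologically, and $\pi_n$ denotes homology. A complex is
\emph{$n$-connective} if $\pi_i=0$ for $i<n$, \emph{connective} if it is
$0$-connective, and \emph{unbounded} if $\pi_i\ne0$ for infinitely many $i$.
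Tensor products and symmetric, exterior, and divided powers of complexes are
derived. Simplicial rings are commutative and are considered up to weak
equivalence; see \cite{Illusie} or \cite[Chapter~25]{SAG}. We use the d\'ecalage
equivalences \cite[I.4.3.2.1]{Illusie}
\begin{equation}\label{eq:decalage}
\Sym^a(E[1])\simeq(\Lambda^aE)[a]
\quad\text{and}\quad
\Sym^a(E[2])\simeq(\Gamma^aE)[2a]
\end{equation}
for connective $E$. The Hilbert series of a graded vector space $W$ is written
$W(t)$.

A connective $S$-complex $E$ with finitely generated homology modules is of
\emph{cotangent type} if there is a map $E\to L[d]$ with perfect cone, for some
$d\in\mathbb Z$. A \emph{test complex} is a bounded complex of finite length
$S$-modules that is not exact. It is enough to use test complexes as coefficients.

\begin{lemma}\label{lem:test}
Let $F$ be an $S$-complex such that $F\otimes_SY$ is unbounded for every test
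complex $Y$. Then $F\otimes_SM$ and $\RHom_S(F,M)$ are unbounded for every nonzero
finitely generated $S$-module $M$.
\end{lemma}

\begin{proof}
For $N\gg0$, the subcomplex of $K\otimes M$ with terms $\m^{N-i}(K_i\otimes M)$
is exact \cite[Chapter~IV]{Serre}. Hence $K\otimes M$ is quasi-isomorphic to a
test complex $Y$. If $F\otimes M$ is bounded, then so is $F\otimes Y$. If
$\RHom(F,M)$ is bounded, then so is $\RHom(F,Y)\simeq(F\otimes Y^\vee)^\vee$,
where $(-)^\vee$ is Matlis duality. Since $Y^\vee$ is also a test complex, neither
case occurs.
\end{proof}

Set $A=k\otimes_RS$. This simplicial $k$-algebra has $\pi_0A=k$, and $\pi_*A$ is
finite-dimensional because $I$ has finite projective dimension. Set
$$
H=\Tor^A(k,k)=\pi_*(k\otimes_Ak).
$$
Let $R[X]\to S$ be a minimal model \cite[\S7.2]{IFR}, and let $x_n$ be the number
of variables of degree $n$. These numbers are the deviations of $R\to S$, up to a
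shift of the index. The dg algebra $k[X]=k\otimes_RR[X]$ is free graded-commutative,
has decomposable differential, and is quasi-isomorphic to the chain algebra of $A$.
We use the following known facts.

\begin{theorem}\label{thm:known}
Assume that $I$ is not a complete intersection.
\begin{enumerate}
\item There is $m\ge1$ such that, for every $n\ge2$, any product of $m+1$ homology
classes of positive degree of $k[X]/(X_{<n})$ is zero.
\item The radius of convergence $\rho$ of $\sum x_nt^n$ satisfies $\rho<1$.
\item One has
$H(t)=\prod_{n\text{ even}}(1+t^{n+1})^{x_n}\prod_{n\text{ odd}}(1-t^{n+1})^{-x_n}$.
In particular, $H(t)$ also has radius of convergence $\rho$.
\item If $\operatorname{char}k=0$, then $\dim_kD_n(S/R;k)=x_n$ for all $n\ge1$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are the finiteness of weak category and the exponential growth
of deviations for maps of finite flat dimension; see \cite[\S\S3--4]{Avramov} and
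\cite{AH}. Part (3) follows from the acyclic closure of $k$ over $k[X]$, described
in \cite[\S7.2]{IFR}. Part (4) is \cite[Theorem~9.5]{Quillen}.

In the rest of this section and in Sections~\ref{sec:zero} and~\ref{sec:positive},
we assume that $I$ is not a complete intersection, and $\rho$ is the number in
Theorem~\ref{thm:known}. The next lemma is a version of a result of Anick
\cite{Anick}.

\begin{lemma}\label{lem:diverge}
One has $\rho>0$ and $H(\rho)=\infty$.
\end{lemma}

\begin{proof}
Let $e$ be the top degree of $\pi_*A$. In a minimal semifree resolution of $k$
over $A$, let $P_n$ be the submodule generated by the basis elements of degree at
most $n$, and let $C_n$ be the cone of $P_n\to k$. Then $C_n$ is
$(n+1)$-connective and $\pi_*(k\otimes_AC_n)=H_{>n}$. Moreover, $\pi_iC_n$ embeds
in $\pi_{i-1}P_n$. Thus the polynomial $c_n(t)=(\pi_*C_n)(t)$ has no constant term,
and
$$
c_n(\rho)\le\dim_k(\pi_*A)\sum_{i=n-e}^n(\dim_kH_i)\rho^i .
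$$
The Postnikov filtration of $C_n$ gives the coefficientwise inequality
$H_{>n}(t)\le c_n(t)H(t)$. Hence $H(t)\le H_{\le n}(t)/(1-c_n(t))$
coefficientwise, and $H(t)$ converges at every $t>0$ with $c_n(t)<1$. This shows
that $\rho>0$ and that $c_n(\rho)\ge1$ for all $n$. If $H(\rho)$ were finite, the
displayed bound would give $c_n(\rho)\to0$.
\end{proof}

\section{Derived conormal modules in characteristic zero}\label{sec:zero}

We first show that, on average, the deviations are smaller than their exponential
growth rate suggests.

\begin{lemma}\label{lem:log}
One has $\sum_{n\le N}x_n\rho^n=O(\log N)$.
\end{lemma}

\begin{proof}
Call an interval of integers $\Lambda=[n,n']$ \emph{short} if $2\le n\le n'\le2n$,
and set $\mu(\Lambda)=\sum_{i\in\Lambda}x_i\rho^i$. Let $m$ be as in
Theorem~\ref{thm:known}(1), and put $c=\rho/(m\,2^{m+1}(m+1)!)$. It is enough to
show that $c\mu(\Lambda)\le1$ for every short interval.

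Suppose that $\mu=\mu(\Lambda)$ satisfies $c\mu>1$. In particular, $\mu>2m$. Let
$W$ be the set of variables with degree in $\Lambda$. They are cycles in
$k[X]/(X_{<n})$, since the differential is decomposable and $n'\le2n$. By the
choice of $m$, every monomial of length $m+1$ in $W$ is a boundary. It therefore
lies in the ideal generated by the elements $\partial y$, $y\in X_{\ge n}$.

Set all variables outside $W$ equal to zero, and let $\partial_jy\in k[W]$ be the
component of length $j$ of the image of $\partial y$. It vanishes unless $j\ge2$
and the degree of $y$ lies in the short interval $\Lambda_j=[jn+1,jn'+1]$. The part
of $k[W]$ of length $m+1$ is spanned by the products of the $\partial_jy$ with
monomials of length $m+1-j$. Evaluating Hilbert series at $\rho$ gives
$$
\frac{(\mu/2)^{m+1}}{(m+1)!}
\le\frac{\mu(\mu-1)\cdots(\mu-m)}{(m+1)!}
\le\rho^{-1}\sum_{j=2}^{m+1}\mu^{m+1-j}\mu(\Lambda_j).
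$$
Here the middle term is a lower bound for the contribution of the squarefree
monomials, since each variable contributes at most $1$ to $\mu$. Hence
$\mu(\Lambda_j)\ge c\mu^j$ for some $j\ge2$, and so $c\mu(\Lambda_j)\ge(c\mu)^j$.

We can repeat the argument with $\Lambda_j$. Since $(jn'+1)+1\le j(n'+1)$, we
obtain arbitrarily large integers $J$ such that
$$
c\sum_{i\le J(n'+1)}x_i\rho^i\ge(c\mu)^J .
$$
This is impossible, because $\sum x_i\rho^it^i$ has radius of convergence $1$.
\end{proof}

The following proposition shows that this kind of growth obstructs exactness. It
holds over every noetherian local ring. The rank functions in its proof are a
variant of those of Chuang and Lazarev \cite{CL}.

\begin{proposition}\label{prop:rank}
Let $F$ be a complex of finitely generated free $S$-modules with $F_n=0$ for $n<0$
and $\partial F\subseteq\m F$. Set $b_n=\rank F_n$. Suppose that $\sum b_nt^n$ has
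radius of convergence $\tau$, where $0<\tau<\infty$, and that
$$
\sum_{n\le N}b_n\tau^n=o(N).
$$
Then $F\otimes_SY$ is unbounded for every test complex $Y$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the category of bounded below complexes of finitely generated
free $S$-modules and chain maps. For a complex $Y$ of finite length modules in
nonnegative degrees and a map $f$ in $\mathcal P$, set
$$
r_Y(f)=\ell\bigl(\operatorname{im}\pi_0(f\otimes Y)\bigr).
$$
A \emph{rank function} is a $[0,\infty]$-valued function on the maps of
$\mathcal P$ that lies in the closure, for pointwise convergence, of the set of
functions $c\,r_Y$ with $c>0$. Rank functions form a compact space. If $r$ is a
rank function and $E\in\mathcal P$ lies in nonnegative degrees, then
$c\,r(-\otimes E)$ is again a rank function, since $r_Y(-\otimes E)=r_{E\otimes Y}$.

Given $r$, set $h_i(E)=r(\mathrm{id}_{E[-i]})$. For $r=r_Y$, this is the length of
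$\pi_i(E\otimes Y)$. The following properties hold for the functions $c\,r_Y$, and
therefore for all rank functions.
\begin{enumerate}
\item[(R1)] For an exact triangle $E'\to E\xrightarrow{g}E''\to E'[1]$ and a map
$f\colon D\to E$, one has $h_i(E)\le h_i(E')+h_i(E'')$ and $r(f)\le r(gf)+h_0(E')$.
\item[(R2)] One has $h_i(E)=0$ if $E$ lies in degrees greater than $i$. Moreover,
$h_i(E\otimes E')\le\sum_l\rank(E_l)\,h_{i-l}(E')$.
\item[(R3)] One has $r(f)=r(f_{\le1})$, where $f_{\le1}$ is the restriction of $f$
to degrees at most $1$.
\item[(R4)] If $E$ lies in nonnegative degrees and $\partial E\subseteq\m E$, then
$h_0(K\otimes E)=\rank(E_0)\,h_0(K)$.
\end{enumerate}

Suppose that $F\otimes Y$ is bounded for a test complex $Y$. After shifting and
truncating, we may assume that $Y$ lies in nonnegative degrees and $\pi_0Y\ne0$.
Fix $a\ge0$ such that $\pi_iY=\pi_i(F\otimes Y)=0$ for $i>a$. Call a rank function
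\emph{adapted} if
$$
h_0(K)=1,\qquad h_i(S)<\infty\text{ for all }i,\qquad
h_i(S)=h_i(F)=0\text{ for }i>a.
$$
Say that $r$ \emph{kills $\m^s$} if $r(f)=0$ for every $f\colon D\to E$ with
$f(D)\subseteq\m^sE$. A multiple of $r_Y$ is adapted and kills some power of $\m$.
Choose an adapted $r$ that kills $\m^s$, with $s$ as small as possible. Then
$s\ge1$, since $h_0(K)=1$. We shall construct an adapted rank function that kills
$\m^{s-1}$.

Set $P_n=F_{\ge n}[-n]$, $B_n=b_n+\cdots+b_{n+a}$, and $C=\max_ih_i(S)$. There is
an exact triangle
\begin{equation}\label{eq:triangle}
F[-n]\longrightarrow P_n\xrightarrow{\ \partial\ }F_{<n}[1-n]\longrightarrow F[1-n],
\end{equation}
where $\partial$ is given by the differential $F_n\to F_{n-1}$. From (R1) and (R2)
we obtain
\begin{equation}\label{eq:Pn}
h_i(P_n)=0\text{ for }i\notin[0,a],
\qquad
h_i(P_n)\le CB_n\text{ for }i\in[0,a].
\end{equation}
Let $i>a$. The exact triangle $P_{n-1}[-1]\to P_n\to S^{b_{n-1}}\to P_{n-1}$ and
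the equality $h_i(F)=0$ give $h_i(F\otimes P_n)\le h_{i+1}(F\otimes P_{n-1})$.
Iterating, and then using (R2) and \eqref{eq:Pn}, we get
\begin{equation}\label{eq:transport}
h_i(F\otimes P_n)\le h_{i+j}(F\otimes P_{n-j})\le C\,B_{i+j-a}\,B_{n-j}
\qquad(i>a,\ 0\le j\le n).
\end{equation}

Next we choose the degrees at which to truncate. Put $\beta_n=b_n\tau^n$, so that
$\limsup\beta_n^{1/n}=1$. Given $\delta>0$, take a large $N$ with
$\beta_N>e^{-\delta N/2}$, and let $n$ maximize $\beta_ne^{-\delta|n-N|}$. Then
$\beta_n>0$, and $\beta_{n+j}\le e^{\delta|j|}\beta_n$ for all $j\in\mathbb Z$.
Moreover, $n\to\infty$ as $N\to\infty$. Letting $\delta\to0$, we find a sequence
$n_\nu\to\infty$ such that $b_{n_\nu}>0$ and
\begin{equation}\label{eq:peaks}
\limsup_{\nu\to\infty}\frac{b_{n_\nu+j}}{b_{n_\nu}}\le\tau^{-j}
\quad\text{for every }j\in\mathbb Z.
\end{equation}
Let $r'$ be a cluster point of the rank functions $r(-\otimes P_{n_\nu})/b_{n_\nu}$,
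and define $h_i'$ accordingly.

We claim that $r'$ is adapted. By (R4), $h'_0(K)=1$. By \eqref{eq:Pn} and
\eqref{eq:peaks}, $h'_i(S)$ is finite for all $i$ and zero for $i>a$. For $i>a$,
\eqref{eq:transport} and \eqref{eq:peaks} give
$$
h'_i(F)\le C\,(1+\tau^{-1}+\cdots+\tau^{-a})\,\tau^jB_{i+j-a}
\quad\text{for every }j\ge0.
$$
The hypothesis on the $b_n$ implies that $\liminf_n\tau^nB_n=0$. Hence $h'_i(F)=0$,
which proves the claim.

Finally, let $f\colon D\to E$ satisfy $f(D)\subseteq\m^{s-1}E$. To compute $r'(f)$,
we may assume by (R3) that $E$ is a bounded complex. With $\partial$ as in
\eqref{eq:triangle}, the map $f\otimes\partial$ is zero modulo $\m^s$. Thus (R1)
gives
$$
r(f\otimes P_n)\le r(f\otimes\partial)+h_n(E\otimes F)=h_n(E\otimes F).
$$
By (R2), the right side vanishes for $n\gg0$. Hence $r'(f)=0$. So $r'$ kills
$\m^{s-1}$, contrary to the choice of $s$.
\end{proof}

\begin{theorem}\label{thm:zero}
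Assume that $I$ is not a complete intersection and that $\operatorname{char}k=0$.
Let $E$ be of cotangent type and let $q\ge1$. Then $\Sym^q(E)\otimes_SY$ is
unbounded for every test complex $Y$.
\end{theorem}

\begin{proof}
Set $V=\pi_*(k\otimes_SE)$. By Theorem~\ref{thm:known}(4), there is an integer $d$
such that $\dim V_n=x_{n-d}$ for $n\gg0$. Let $F$ be the minimal free resolution of
the complex $\Sym^q(E)$. Since $\operatorname{char}k=0$, the space $k\otimes F$ is
the $q$th graded symmetric power of $V$. Lemma~\ref{lem:log} gives
$$
\sum_{n\le N}(\rank F_n)\rho^n=O\bigl((\log N)^q\bigr).
$$
In particular, $(k\otimes F)(t)$ has radius of convergence at least $\rho$. The
products of $q-1$ fixed distinct basis elements of $V$ with each of the remaining
basis elements are linearly independent, so the radius is exactly $\rho$. Since
$0<\rho<1$, Proposition~\ref{prop:rank} applies.
\end{proof}

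\section{Derived conormal modules in positive residue characteristic}\label{sec:positive}

In this section $\operatorname{char}k=p>0$; the ring $R$ need not contain a field.
Estimates for Hilbert series refer to real $t\in[\rho/2,\rho)$, and $C$ denotes a
constant independent of $t$. We begin with the growth estimate. Our reference for
graded Hopf algebras and restricted Lie algebras is \cite{MM}.

\begin{lemma}\label{lem:hopf}
Let $\g$ be a positively graded restricted Lie algebra over $k$ such that $\g(t)$
has radius of convergence $\rho$. Let $U$ be its restricted enveloping algebra and
$U^*$ the graded dual of $U$. Assume that $\Tor^U(k,U^*)\ne0$. Let
$\g_1\subseteq\g_2\subseteq\cdots$ be graded subspaces with union $\g$ such that
$[\g,\g_a]\subseteq\g_{a-1}$ for $a\ge2$. Then
$$
(\g/\g_1)(t)\le C\log\bigl(2+\g(t)\bigr).
$$
\end{lemma}

\begin{proof}
We first pass to a locally finite quotient of $U$. Choose a homogeneous basis
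$\mathcal B$ of $\g$ that contains a basis of each $\g_a$. For $x\in\mathcal B$, let
$a(x)$ be the least $a$ with $x\in\g_a$. Call $x$ even if its degree is even or if
$p=2$. Let $\mathfrak a$ be the span of $\g_1$ and of the elements $x^{p^e}$, where
$x\in\mathcal B$ is even and $e\ge a(x)$. For these elements,
$$
[x^{p^e},\g]=\operatorname{ad}(x)^{p^e}\g\subseteq\g_1 .
$$
Hence $[\mathfrak a,\g]\subseteq\g_1$. By Jacobson's formula, $\mathfrak a$ is also
closed under $p$th powers, so it is a restricted ideal. Since $\rho<1$,
\begin{equation}\label{eq:powers}
(\mathfrak a/\g_1)(t)\le\sum_{e\ge1}\g(\rho^{p^e})<\infty.
\end{equation}
Let $U''$ and $U'$ be the restricted enveloping algebras of $\mathfrak a$ and
$\g/\mathfrak a$.

Start with a finite subset of $\mathcal B$, and repeatedly adjoin the basis
elements outside $\g_1$ that occur in brackets of its members. The largest value of
$a(x)$ among the new elements drops at each step, so we end with a finite set. Its
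span is closed under brackets modulo $\g_1$, and its even members are nilpotent in
$U'$. It therefore generates a finite-dimensional Hopf subalgebra of $U'$. Thus
$U'$ is the union of an increasing sequence of finite-dimensional Hopf subalgebras
$U'_i$.

Consider the $U'$-modules $M_j=\Tor_j^{U''}(k,U^*)$. We claim that $M_j$ is free
over every $U'_i$. The algebra $U'$ is free over $U'_i$, and $U_i'$ is a Frobenius
algebra, so $(U')^*$ is free over $U'_i$. Hence so is $(U')^*\otimes M_j$, with the
diagonal action. Now $(U')^*$ is a subalgebra of $U^*$ on which $U''$ acts
trivially. The unit and the multiplication exhibit $U^*$ as a $U$-module retract of
$(U')^*\otimes U^*$. Therefore $M_j$ is a retract of $(U')^*\otimes M_j$. Since
$U'_i$ is local, the claim follows.

By the claim, $\Tor^{U'}_{>0}(k,M_j)=0$. The Hochschild--Serre spectral sequence
then gives $\Tor_j^U(k,U^*)=k\otimes_{U'}M_j$. By hypothesis, for some $j$ there is
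a homogeneous $w\in M_j$ that is nonzero in $k\otimes_{U'}M_j$. It is nonzero in
each $k\otimes_{U'_i}M_j$, so its annihilator in each $U'_i$ is zero. Thus
$U'w\cong U'$.

On the other hand, $M_j$ is the homology of the bar complex with terms
$(U'')^{\otimes j}\otimes U^*$. The action of $U$ on $M_j$ is induced by the
diagonal action on this complex, where $U$ acts on $U''$ by conjugation. Let
$U^{\le s}$ be the span of all products of at most $s$ elements of $\g$. It is
stable under conjugation. Also, every element of $U^*$ generates a
finite-dimensional $U$-submodule. Hence the orbit of a cycle representing $w$ lies
in $(U^{\le s})^{\otimes j}\otimes W$, for some $s$ and some finite-dimensional $W$.
It follows that
$$
2^{(\g/\mathfrak a)(t)}\le U'(t)\le C\bigl(1+\g(t)\bigr)^{sj}.
$$
The first inequality uses the Poincar\'e--Birkhoff--Witt theorem and the bound
$2^y\le1+y$ for $0\le y\le1$. Take logarithms and use \eqref{eq:powers}.
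\end{proof}

We now construct the operation $\vartheta$. Let $T$ be a simplicial
$\mathbb F_p$-algebra with Frobenius endomorphism $\varphi$, and let $B$ be an
augmented simplicial $T$-algebra. Set
$$
\Sigma B=T\otimes_BT\quad\text{and}\quad\cot B=T\otimes_BL_{B/T}.
$$
Then $\Sigma$ is the suspension in augmented $T$-algebras, and
$\cot\Sigma B\simeq(\cot B)[1]$. Let $J^a(B)$ be the $a$th power of the
augmentation ideal of a cofibrant model of $B$, so that
$J^a(B)/J^{a+1}(B)\simeq\Sym^a_T(\cot B)$. For $a\ge1$ and a connective $T$-module
$E$, take colimits along the suspension maps:
$$
N^a(B)=\operatorname*{colim}_jJ^a(\Sigma^jB)[-j],
\qquad
\cS^a(E)=\operatorname*{colim}_j\Sym_T^a(E[j])[-j].
$$
We write $N=N^1$. There are exact triangles
$N^{a+1}(B)\to N^a(B)\to\cS^a(\cot B)$. The functors $N^a$ and $\cS^a$ commute with
suspension and with base change in $T$.

\begin{lemma}\label{lem:stable}
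The following statements hold.
\begin{enumerate}
\item Each $\cS^a$ preserves direct sums. One has $\cS^1(E)=E$, and $\cS^a=0$ for
$1<a<p$.
\item If $E$ is $n$-connective, then $\cS^a(E)$ is $(n+2a-2)$-connective. If $T$ is
a field, then $N^a(B)$ is $(2a-2)$-connective.
\item There is a natural map $\kappa\colon\cS^p(E)\to\varphi^*E[2p-2]$, compatible
with base change. If $T$ is a field, then $\kappa$ is surjective on homology.
\item Let $a\ge2$ and $d>0$, and let $\alpha\colon T[n+d]\to T[n]$ be a $T$-linear
map. Then $\cS^a(\alpha)$ is zero on homology.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The mixed terms in $\Sym^a(E[j]\oplus E'[j])$ are $2j$-connective, so they
disappear in the colimit. Also, $\cS^a$ preserves filtered colimits. For $1<a<p$,
the module $\Sym^a(E[j])$ is a retract of $E[j]^{\otimes a}$, which is
$2j$-connective.

(2) The first statement follows from \eqref{eq:decalage}. Let $j\ge2$. All
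quotients $J^a/J^{a'}$ for $\Sigma^jB$ are $(j+2a-2)$-connective. Over a field,
$J^{a'}(\Sigma^jB)$ is $a'$-connective by Quillen's convergence theorem
\cite[Theorem~6.12]{Quillen}. Hence $J^a(\Sigma^jB)$ is $(j+2a-2)$-connective.

(3) The rule $\gamma_p(e)\mapsto1\otimes e$ defines a natural map
$\Gamma^pE\to\varphi^*E$. By \eqref{eq:decalage}, we get a map
$\Sym^p(E[2])\to\varphi^*E[2p]$. Since $\varphi^*$ commutes with shifts, it passes
to the colimit and defines $\kappa$. The map $\Gamma^pT\to\varphi^*T$ is an
isomorphism, so $\kappa$ is surjective on homology for $E=T$. Over a field, every
$E$ is a sum of shifts of $T$.

(4) Represent $\alpha$ by a pointed map from the simplicial sphere $\mathbf S^d$ to
$T$. For a cofibrant simplicial $T$-module $E$, the composite
$$
\mathbf S^d\wedge\Sym^aE\longrightarrow\Sym^a(\mathbf S^d\wedge E)
\xrightarrow{\Sym^a(\alpha)}\Sym^aE
$$
is multiplication by the pointwise power $\alpha^a\colon\mathbf S^d\to T$. This
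power factors through the diagonal $\mathbf S^d\to\mathbf S^{ad}$, so it is
null-homotopic. The first map is the $d$-fold suspension map, which becomes an
equivalence in the colimit defining $\cS^a$.
\end{proof}

By Lemma~\ref{lem:stable}(1), there is an exact triangle
$N^p(B)\to N(B)\to\cot B$. Its connecting map gives a $T$-linear map
$$
\vartheta\colon\cot B\longrightarrow N^p(B)[1]\longrightarrow\cS^p(\cot B)[1]
\xrightarrow{\ \kappa\ }\varphi^*(\cot B)[2p-1].
$$
It is natural in $B$. It commutes with base change and, up to sign, with
suspension. Composing $\vartheta$ with its Frobenius pullbacks defines
$$
\vartheta^r\colon\cot B\longrightarrow(\varphi^r)^*(\cot B)[r(2p-1)].
$$

We want to show that $\vartheta$ is far from nilpotent for $B=A$. Extending the
field $k$ changes neither the rank of $\vartheta^r$ nor the series $H(t)$. So,
through the end of Proposition~\ref{prop:theta}, we replace $k$ by its algebraic
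closure and $A$ by its base change.

Set $G=\Sigma A$. It is a cogroup in the homotopy category of augmented
$k$-algebras, and $H=\pi_*G$ is a connected commutative Hopf algebra. Its dual is
the Yoneda algebra $U=\Ext_A(k,k)$; see \cite[\S2]{BI}. Recall from \cite{Cartan}
that the normalized chain algebra of a simplicial $k$-algebra is strictly
graded-commutative and has divided powers. In particular,
\begin{equation}\label{eq:cartan}
z^2=0\text{ if }\deg z\text{ is odd},
\qquad
z^p=0\text{ if }\deg z\text{ is even and positive},
\end{equation}
already for chains $z$. It follows that $U$ is primitively generated. It is thus
the restricted enveloping algebra of its Lie algebra $\g$ of primitive elements
\cite[4.20 and 6.11]{MM}. The space $\g$ is dual to the space $QH$ of
indecomposables. The Poincar\'e--Birkhoff--Witt theorem gives
$2^{\g(t)}\le H(t)\le e^{p\g(t)}$ for all $0\le t\le1$. By Lemma~\ref{lem:diverge},
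$\g(t)$ has radius of convergence $\rho$, and
\begin{equation}\label{eq:diverge}
\g(t)\to\infty\quad\text{as }t\to\rho.
\end{equation}

\begin{lemma}\label{lem:suspension}
The map $J^1(G)\to N(G)$ induces an injection $\sigma\colon QH\to\pi_*N(G)$, and
$(\operatorname{coker}\sigma)(t)\le C$.
\end{lemma}

\begin{proof}
We use Cartan's method. Each $H^{(j)}=\pi_*\Sigma^jG$, $j\ge0$, is a connected
commutative Hopf algebra of finite type, with generators in degrees greater than
$j$. By Borel's structure theorem \cite[7.11]{MM}, it is presented by a minimal set
of generators and the relations \eqref{eq:cartan}. These relations hold for chains,
so a choice of cycles gives a quasi-isomorphism of commutative dg algebras from
$H^{(j)}$ to the chain algebra of $\Sigma^jG$. Therefore
$$
H^{(j+1)}\cong\Tor^{H^{(j)}}(k,k)
$$
as algebras, and the suspension map sends $QH^{(j)}$ isomorphically onto $\Tor_1$.
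Hence $QH^{(j)}[1]$ injects into $QH^{(j+1)}$. The suspension map kills products,
so $\pi_*N(G)$ is the union of the spaces $QH^{(j)}[-j]$. This proves that $\sigma$
is injective.

A generator of $H^{(j)}$ of degree $d$ contributes a tensor factor to $H^{(j+1)}$.
If $d$ is odd or $p=2$, this factor is a divided power algebra on a class of degree
$d+1$. Otherwise it is the tensor product of an exterior algebra on a class of
degree $d+1$ and a divided power algebra on a class of degree $pd+2$. In both
cases, besides the class of degree $d+1$, there is one algebra generator for each
$i\ge1$, and its degree is at least $p^id+2$. Write $d=n+j$ with $n\ge1$. Then
$p^id+2-(j+1)\ge2n+i+j$. So the Hilbert series $f_j(t)$ of $QH^{(j)}[-j]$ satisfy
$$
f_{j+1}(t)-f_j(t)\le\frac{t^{j+1}}{1-t}\,f_j(t^2)\qquad(0\le t<\rho).
$$
Since $f_j(t^2)\le f_j(t)$ and $\prod_j(1+t^{j+1}/(1-t))$ converges, the limit
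$f_\infty(t)$ is finite for $t<\rho$. Summing over $j$ gives
$f_\infty(t)-f_0(t)\le f_\infty(\rho^2)/(1-\rho)^2$.
\end{proof}

Let $Z^a$ be the image of $\pi_*N^a(G)$ in $\pi_*N(G)$. Then
$$
Z:=Z^2=\ker\bigl(\pi_*N(G)\longrightarrow\pi_*\cot G\bigr).
$$
The obstructions that we shall meet lie in $Z$. The next lemma says that this space
is small.

\begin{lemma}\label{lem:small}
One has $Z(t)\le C\log\bigl(2+\g(t)\bigr)$.
\end{lemma}

\begin{proof}
Let $c\colon G\to G\otimes_kG$ be the conjugation map of the cogroup $G$, dual to
$(g,h)\mapsto ghg^{-1}$. Its composite with the augmentation of the second factor
is null-homotopic. So $c$ extends to an endomorphism of the augmented $G$-algebra
$G\otimes_kG$, where $G$ acts through the first factor. Apply $N^a$ over the base
$T=G$. By base change, we obtain maps
$$
\pi_*N^a(G)\longrightarrow H\otimes_k\pi_*N^a(G).
$$
Pairing the first factor with a homogeneous $u\in\g$ gives operators $u_*$ on the
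spaces $\pi_*N^a(G)$, and likewise on $\pi_*\cS^a(\cot G)$ and on
$H_{>0}=\pi_*J^1(G)$. They are compatible with the natural maps between these
spaces. On $H_{>0}$, the operator $u_*$ is dual to $[u,-]$, up to sign.

The endomorphism induced on $G\otimes_k\cot G$ is a matrix with homogeneous entries
in $H$. Let $a\ge2$. By Lemma~\ref{lem:stable}(1) and (4), only the entries in
$H_0=k$ contribute on homology after applying $\cS^a$. Since $u$ vanishes on $H_0$,
the operator $u_*$ is zero on $\pi_*\cS^a(\cot G)$. Consequently,
$$
u_*Z^a\subseteq Z^{a+1}\quad\text{for }a\ge2.
$$
Let $\g_a\subseteq\g$ be the annihilator of $\sigma^{-1}(Z^{a+1})\subseteq QH$. Then
$[\g,\g_a]\subseteq\g_{a-1}$ for $a\ge2$. By Lemma~\ref{lem:stable}(2), the space
$Z^a$ vanishes in any fixed degree for $a\gg0$. Since $\sigma$ is injective, the
union of the $\g_a$ is $\g$.

We check the remaining hypothesis of Lemma~\ref{lem:hopf}. Let
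$\mathcal U=\RHom_A(k,k)$, a dg algebra with homology $U$. The $A$-module $A$ is a
finite iterated extension of shifts of $k$. Hence $k=\RHom_A(A,k)$ is a nonzero
perfect $\mathcal U$-module, and so $\RHom_{\mathcal U}(k,\mathcal U)\ne0$. This
complex is the $k$-dual of $\mathcal U^*\otimes_{\mathcal U}k$. The K\"unneth
spectral sequence gives $\Tor^U(U^*,k)\ne0$, and the antipode gives
$\Tor^U(k,U^*)\ne0$.

The space $Z\cap\sigma(QH)$ is dual to $\g/\g_1$. The result now follows from
Lemmas~\ref{lem:hopf} and~\ref{lem:suspension}.
\end{proof}

\begin{proposition}\label{prop:theta}
For every $r\ge1$, the map $\vartheta^r$ is nonzero on $\pi_n\cot A$ for infinitely
many $n$.
\end{proposition}

\begin{proof}
We may replace $A$ by $G$. We work in the Spanier--Whitehead category of augmented
simplicial $k$-algebras, in which suspension is formally inverted. Its morphism
groups are $\{B,B'\}=\operatorname{colim}_j[\Sigma^jB,\Sigma^jB']$, and cofiber
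sequences give long exact sequences. The functors $N^a$ and $\cot$ and the map
$\vartheta$ extend to this category, and $\{\Sym_k(k[d]),B\}=\pi_dN(B)$.

Fix $n\ge1$ and set $d_s=n+s(2p-1)$. We construct objects $B_0\to B_1\to\cdots$,
with an additional grading by weight, such that $\pi_*\cot B_s$ has a basis
$y_0,\ldots,y_s$ with
$$
\deg y_i=d_i,\qquad\operatorname{weight}(y_i)=p^i,\qquad
\vartheta(y_i)=1\otimes y_{i-1}\quad(i\ge1).
$$
Let $B_0=\Sym_k(k[n])$, with generator of weight $1$. Suppose that $B_s$ is given.
By Lemma~\ref{lem:stable}(3), there is a class $\xi$ in $\pi_*\cS^p(\cot B_s)$ of
weight $p^{s+1}$ and degree $d_s+2p-2$ such that $\kappa(\xi)=1\otimes y_s$. The
part of $N^{p+1}(B_s)$ of weight $p^{s+1}$ has a finite filtration with quotients
$$
\cS^{p^{l+1}}(k[d_{s-l}]),\qquad1\le l\le s.
$$
Since $2p^{l+1}-2-l(2p-1)\ge2p-2$, Lemma~\ref{lem:stable}(2) shows that they are all
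$(d_s+2p-2)$-connective. Hence $\xi$ lifts to a class
$\omega_s\in\pi_{d_{s+1}-1}N^p(B_s)$ of weight $p^{s+1}$.

Let $B_{s+1}$ be the cofiber of the stable map $\Sym_k(k[d_{s+1}-1])\to B_s$ given by
the image of $\omega_s$ in $\pi_*N(B_s)$. This map is zero on $\cot$, so
$\pi_*\cot B_{s+1}$ has one new basis element, of degree $d_{s+1}$ and weight
$p^{s+1}$. The class $\omega_s$ dies in $\pi_*N(B_{s+1})$. Its image in
$\pi_*N^p(B_{s+1})$ is therefore the boundary of some
$y_{s+1}\in\pi_{d_{s+1}}\cot B_{s+1}$. Then
$\vartheta(y_{s+1})=\kappa(\xi)=1\otimes y_s$, as required.

Let $W_s\subseteq\{B_0,G\}=\pi_nN(G)$ be the subgroup of maps that extend to $B_s$.
A map $f\in\{B_s,G\}$ extends to $B_{s+1}$ if and only if the image $o(f)$ of
$\omega_s$ in $\pi_*N(G)$ is zero. Since $\omega_s$ comes from $N^p$, we obtain a
homomorphism
$$
o\colon\{B_s,G\}\longrightarrow Z_{d_{s+1}-1}.
$$
Let $O_s$ be the image under $o$ of the maps that vanish on $B_0$. Then $o$ induces
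an injection
$$
W_s/W_{s+1}\longrightarrow Z_{d_{s+1}-1}/O_s.
$$
The weight grading gives an action of $k^\times$ on $B_s$. Precomposing $f$ with
$\lambda\in k^\times$ multiplies its restriction to $B_0$ by $\lambda$, and it
multiplies $o(f)$ by $\lambda^{p^{s+1}}$. Since $k$ is perfect, $W_s$ and $O_s$ are
vector subspaces, and the injection is semilinear with respect to an automorphism of
$k$. Hence $\dim W_s/W_{s+1}\le\dim Z_{d_{s+1}-1}$.

Suppose that $\vartheta^r$ vanishes on $\pi_{d_r}\cot G$. For $f\in\{B_r,G\}$, we
then have $1\otimes f(y_0)=\pm\vartheta^r(f(y_r))=0$. Thus $W_r\subseteq Z_n$, and so
$$
\dim\pi_nN(G)\le\dim Z_n+\sum_{s=1}^r\dim Z_{n+s(2p-1)-1}.
$$
If this held for all large $n$, Lemmas~\ref{lem:suspension} and~\ref{lem:small} would
give
$$
\g(t)\le(\pi_*N(G))(t)\le C\log\bigl(2+\g(t)\bigr).
$$
This contradicts \eqref{eq:diverge}.
\end{proof}

We return to the original residue field, and use $\vartheta^r$ to pass from
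coefficients in $k$ to arbitrary test complexes.

\begin{theorem}\label{thm:positive}
Assume that $I$ is not a complete intersection and that $\operatorname{char}k=p>0$.
Let $E$ be of cotangent type and let $q\ge1$. Then $\Sym^q(E)\otimes_SY$ is
unbounded for every test complex $Y$.
\end{theorem}

\begin{proof}
Set
$$
T=S\otimes_{\mathbb Z[z_1,\ldots,z_e]}\mathbb F_p,
$$
where the $z_i$ map to generators of $\m$ in $S$ and to zero in $\mathbb F_p$. This is
a simplicial $\mathbb F_p$-algebra. As an $S$-complex, it is the Koszul complex on
$p,z_1,\ldots,z_e$. Thus it is perfect, $\pi_0T=k$, and $\pi_iT=0$ for $i>r:=e+1$.

The map $\varphi^r\colon T\to T$ factors through $T\to k$; compare \cite[\S11]{BS}.
Indeed, each Postnikov map $\tau_{\le i}T\to\tau_{\le i-1}T$ is a square-zero
extension \cite[Lemma~2.2.1.1]{TV}. It can therefore be represented by a surjection
of simplicial $\mathbb F_p$-algebras whose kernel has square zero. Frobenius kills
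this kernel, so the Frobenius of $\tau_{\le i}T$ factors through $\tau_{\le i-1}T$.
The assertion follows by induction on $i$. As a consequence, the pullback of any
$T$-module along $\varphi^r$ is extended from $k$, and so it is a direct sum of
shifts of $T$.

The augmented $T$-algebra $B=T\otimes_RS$ satisfies $\cot B\simeq T\otimes_SL$ and
$k\otimes_TB\simeq A$. Compose its operation $\vartheta^r$ with the projections onto
the summands of the target. By Proposition~\ref{prop:theta}, for infinitely many $n$
we obtain a map $T\otimes_SL\to T[n]$ that is nonzero after applying $k\otimes_T-$.
Since $E$ is of cotangent type, the same is true with $E$ in place of $L$.

Choose such maps in degrees $n_1<\cdots<n_q$. Together they give a map
$T\otimes_SE\to\bigoplus_iT[n_i]$ that is split surjective after applying
$k\otimes_T-$. Apply $\Sym^q_T$ and project onto the tensor product of the $q$
summands. This yields a map
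$$
g\colon T\otimes_S\Sym^q(E)\longrightarrow T[n],\qquad n=n_1+\cdots+n_q,
$$
such that $k\otimes_Tg$ is split surjective. The integer $n$ can be taken arbitrarily
large.

The $T$-module $Y'=T\otimes_SY$ is nonzero and bounded. Let $\pi_dY'$ be its top
homology module. This is a $k$-vector space, so there is a $T$-linear map
$k[d]\to Y'$ that is injective on $\pi_d$. We obtain a commutative square
$$
\begin{array}{ccc}
\Sym^q(E)\otimes_Sk[d]&\longrightarrow&\Sym^q(E)\otimes_SY'\\
\big\downarrow&&\big\downarrow\\
k[n+d]&\longrightarrow&Y'[n]
\end{array}
$$
with vertical maps induced by $g$. On $\pi_{n+d}$, the left map is surjective and
the bottom map is injective. Hence $\pi_{n+d}(\Sym^q(E)\otimes_SY')\ne0$. Thus
$T\otimes_S\Sym^q(E)\otimes_SY$ is unbounded. Since $T$ is perfect over $S$, the
complex $\Sym^q(E)\otimes_SY$ is unbounded as well.
\end{proof}

\section{Complete intersection criteria}\label{sec:main}

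The two preceding sections together prove Herzog's conjecture, which is the case
$M=S$ of the implication $(2)\Rightarrow(1)$ below.

\begin{theorem}\label{thm:main}
Let $R$ be a noetherian local ring, let $I\subsetneq R$ be an ideal of finite
projective dimension, and let $S=R/I$. Fix a nonzero finitely generated $S$-module $M$
and an integer $q\ge1$. The following are equivalent:
\begin{enumerate}
\item $I$ is a complete intersection;
\item $D_n(S/R;M)=0$ for all $n\gg0$;
\item $D^n(S/R;M)=0$ for all $n\gg0$;
\item $\Tor^S_n(\cC^q,M)=0$ for all $n\gg0$;
\item $\Ext_S^n(\cC^q,M)=0$ for all $n\gg0$.
\end{enumerate}
In particular, if $\cC^q$ has bounded homology for one $q\ge1$, then
$\cC^a\simeq I^a/I^{a+1}$ is a free $S$-module for every $a\ge1$.
\end{theorem}

\begin{proof}
If $I$ is a complete intersection, then $L[-1]\simeq I/I^2$ is free. Hence
$\cC^a\simeq I^a/I^{a+1}$ is free for every $a$, and (2)--(5) hold.

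Suppose that $I$ is not a complete intersection. Apply Theorem~\ref{thm:zero} or
Theorem~\ref{thm:positive}, according to the characteristic of $k$, with $E=L[-1]$. By
Lemma~\ref{lem:test}, both (4) and (5) fail. The case $q=1$ shows that (2) and (3) fail.
\end{proof}

In the next statement, locally complete intersection homomorphisms are understood in
the sense of \cite{Avramov}. Part (1) needs no finite type hypothesis.

\begin{corollary}\label{cor:global}
Let $P\to S$ be a homomorphism of noetherian rings that is locally of finite flat
dimension.
\begin{enumerate}
\item The map $P\to S$ is locally complete intersection if and only if $L_{S/P}$ has
bounded homology.
\item Suppose that $P$ is regular and that $S$ is essentially of finite type over $P$.
Fix $q\ge1$. Then $S$ is locally a complete intersection if and only if
$\Lambda^qL_{S/P}$ has bounded homology.
\end{enumerate}
\end{corollary}

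\begin{proof}
If the map is locally complete intersection, then $L_{S/P}$ has flat dimension at most
one \cite[Theorem~1.2]{Avramov}. In case (2) it is then perfect, and so are its exterior
powers. For the converse statements, we may assume that $P\to S$ is a local homomorphism.

(1) Take a Cohen factorization $P\to R\to\widehat S$. The second map is surjective and
has finite projective dimension \cite[\S3]{Avramov}. By \cite[Lemma~1.7]{Avramov}, the
cone of $\widehat S\otimes_SL_{S/P}\to L_{\widehat S/R}$ becomes bounded after tensoring
with the residue field. The same then holds for any test complex. Let $Y$ be a test
complex quasi-isomorphic to the Koszul complex $K$ of $S$. If $L_{S/P}$ is bounded, then
so is $L_{S/P}\otimes_SY$, and hence so is $L_{\widehat S/R}\otimes_{\widehat S}Y$. By
Theorems~\ref{thm:zero} and~\ref{thm:positive}, the kernel of $R\to\widehat S$ is a
complete intersection.

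(2) Write $S=R/I$, where $R$ is a localization of a polynomial ring over $P$. The map
$L_{S/P}\to L_{S/R}$ has perfect cone, so $E=L_{S/P}[1]$ is of cotangent type. By
\eqref{eq:decalage}, $\Sym^q(E)\simeq(\Lambda^qL_{S/P})[q]$. Now apply
Theorems~\ref{thm:zero} and~\ref{thm:positive} and Lemma~\ref{lem:test}.
\end{proof}

Neither finiteness hypothesis in Theorem~\ref{thm:main} can be omitted.

\begin{example}\label{ex:sharp}
Let $R=k[x]/(x^2)$ and $I=(x)$. Then $L$ has homology only in degrees one and two. The
ideal $I$ has infinite projective dimension and is not a complete intersection.

Next, let $I$ be any prime ideal in a regular local ring $R$, and let $M$ be the fraction
field of $S$. Since $IR_I$ is generated by a regular sequence, $D_n(S/R;M)=0$ for all
$n\ge2$, whether or not $I$ is a complete intersection.
\end{example}

\begin{thebibliography}{99}

\bibitem{Andre} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Grundlehren Math. Wiss. 206, Springer, 1974.

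\bibitem{Anick} D. J. Anick, \emph{The smallest singularity of a Hilbert series}, Math. Scand. 51 (1982), 35--44.

\bibitem{IFR} L. L. Avramov, \emph{Infinite free resolutions}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem{Avramov} L. L. Avramov, \emph{Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology}, Ann. of Math. (2) 150 (1999), 455--487.

\bibitem{AH} L. L. Avramov and S. Halperin, \emph{On the non-vanishing of cotangent homology}, Comment. Math. Helv. 62 (1987), 169--184.

\bibitem{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017), 329--423.

\bibitem{Briggs} B. Briggs, \emph{Vasconcelos' conjecture on the conormal module}, Invent. Math. 227 (2022), 415--428.

\bibitem{BI} B. Briggs and S. B. Iyengar, \emph{Rigidity properties of the cotangent complex}, J. Amer. Math. Soc. 36 (2023), 291--310.

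\bibitem{Cartan} H. Cartan, \emph{Alg\`ebres d'Eilenberg--Mac Lane et homotopie}, S\'eminaire Henri Cartan 7 (1954/55).

\bibitem{CL} J. Chuang and A. Lazarev, \emph{Rank functions on triangulated categories}, J. Reine Angew. Math. 781 (2021), 127--164.

\bibitem{FHJLT} Y. F\'elix, S. Halperin, C. Jacobsson, C. L\"ofwall, and J.-C. Thomas, \emph{The radical of the homotopy Lie algebra}, Amer. J. Math. 110 (1988), 301--322.

\bibitem{FHT82} Y. F\'elix, S. Halperin, and J.-C. Thomas, \emph{The homotopy Lie algebra for finite complexes}, Publ. Math. IH\'ES 56 (1982), 179--202.

\bibitem{FHT09} Y. F\'elix, S. Halperin, and J.-C. Thomas, \emph{The structure of homotopy Lie algebras}, Comment. Math. Helv. 84 (2009), 807--833.

\bibitem{FHT13} Y. F\'elix, S. Halperin, and J.-C. Thomas, \emph{The ranks of the homotopy groups of a finite dimensional complex}, Canad. J. Math. 65 (2013), 82--119.

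\bibitem{Ferrand} D. Ferrand, \emph{Suite r\'eguli\`ere et intersection compl\`ete}, C. R. Acad. Sci. Paris 264 (1967), A427--A428.

\bibitem{Ficarra} A. Ficarra, \emph{Cotangent functors and Herzog's last theorem}, arXiv:2501.13867.

\bibitem{Gerko} A. Gerko, \emph{On the structure of the set of semidualizing complexes}, Illinois J. Math. 48 (2004), 965--976.

\bibitem{Goerss} P. G. Goerss, \emph{On the Andr\'e--Quillen cohomology of commutative $\mathbb F_2$-algebras}, Ast\'erisque 186 (1990).

\bibitem{HaMinh} T. H. H\`a and N. C. Minh, \emph{Cohen--Macaulay higher conormal and K\"ahler differential modules of squarefree monomial ideals}, arXiv:2609.18071.

\bibitem{Herzog} J. Herzog, \emph{Homological properties of the module of differentials}, lectures given in Recife in 1980, with an appendix by B. Briggs and S. B. Iyengar, arXiv:2502.14159.

\bibitem{Illusie} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

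\bibitem{SAG} J. Lurie, \emph{Spectral algebraic geometry}, manuscript, 2018.

\bibitem{MM} J. W. Milnor and J. C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) 81 (1965), 211--264.

\bibitem{Quillen} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. 17, Amer. Math. Soc., 1970, 65--87.

\bibitem{Schurg} T. Sch\"urg, \emph{Quillen's finiteness conjecture for the cotangent complex in positive characteristic}, arXiv:2610.03208.

\bibitem{Serre} J.-P. Serre, \emph{Local algebra}, Springer, 2000.

\bibitem{TV} B. To\"en and G. Vezzosi, \emph{Homotopical algebraic geometry II}, Mem. Amer. Math. Soc. 193 (2008), no.~902.

\bibitem{Turner} J. M. Turner, \emph{Nilpotency in the homotopy of simplicial commutative algebras}, arXiv:math/0201064.

\bibitem{Ulrich} B. Ulrich, \emph{Vanishing of cotangent functors}, Math. Z. 196 (1987), 463--484.

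\bibitem{Vasconcelos} W. V. Vasconcelos, \emph{Ideals generated by $R$-sequences}, J. Algebra 6 (1967), 309--316.

\end{thebibliography}

\end{document}
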